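\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{bm,fullpage,hyperref,booktabs}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\SetKwProg{Procedure}{Procedure}{}{}

\newcommand{\E}{\mathop{\mathbf{E}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[theorem]{Definition}

\title{Dynamic Vertex Cover with Constant Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $(2+\epsilon)$-approximate vertex cover of a graph undergoing edge insertions and deletions can be maintained in constant amortized time. When every single update must be fast, however, the best known bound has been $O(\log n)$. We close this gap with a deterministic algorithm whose worst-case update time is $O(\epsilon^{-3})$. We also obtain constant worst-case update time for a $(2+\epsilon)$-approximation of the maximum matching size, deterministically, and for a matching that is $(2+\epsilon)$-approximate in expectation.

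Our main tool is the residual distance, which Kumabe and Yoshida used to prove that the primal-dual algorithm for vertex cover is Lipschitz continuous. We turn it into a potential function that pays for all repairs and is never much larger than the optimal value. A counting version of the same idea shows that the average query complexity of randomized greedy matching equals the average degree, which removes the logarithmic factor from a bound of Behnezhad (FOCS'21).
\end{abstract}

\tableofcontents

\section{Introduction}

Many graphs change over time, and recomputing a solution after each change is too expensive. Dynamic algorithms repair the previous solution instead. Their guarantees are often amortized, so a single update may still take a long time, which is a problem when each response has a deadline. The minimum vertex cover problem is a basic example. Bhattacharya and Kulkarni~\cite{BK19} showed that a $(2+\epsilon)$-approximate solution can be maintained deterministically in constant amortized time. The worst-case bound has been reduced from $O(\log^3 n)$~\cite{BHN17} to $O(\log^2 n)$~\cite{BHNW21} and then to $O(\log n)$~\cite{SUZ24}. To our knowledge, it has remained open whether constant worst-case update time is possible for any constant approximation ratio. In this work, we answer this question affirmatively, with ratio $2+\epsilon$, by adapting an argument from the work of Kumabe and Yoshida~\cite{KY} on Lipschitz continuous algorithms.

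\subsection{Worst-Case Update Time}

We consider a simple unweighted graph $G=(V,E)$ on a fixed set of $n$ vertices. The graph initially has no edges, and an \emph{update} inserts or deletes one edge. A \emph{vertex cover} is a vertex set that meets every edge. A \emph{fractional matching} is a vector $y\in\mathbb{R}_{\geq 0}^E$ with $y(v):=\sum_{e\ni v}y_e\leq 1$ for all $v\in V$, and its \emph{size} is $|y|:=\sum_e y_e$. We write $\tau(G)$ for the minimum size of a vertex cover and $\mu(G)$ for the maximum size of a matching. Recall that $|y|\leq\tau(G)\leq 2\mu(G)$.

\begin{Definition}[Worst-case update time]
An algorithm \emph{maintains} a solution with \emph{worst-case update time} $T$ if it spends time at most $T$ on each update, after which a solution for the current graph is stored explicitly in memory.
\end{Definition}

The guarantees of a deterministic algorithm hold even when updates are chosen after seeing its output. For our randomized algorithm, we assume an \emph{oblivious} adversary, who fixes the update sequence in advance.

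\subsection{Our Results}

\begin{table}[t!]
\centering
\caption{Update times for approximation ratio $2+\epsilon$. The notation $O_\epsilon$ hides factors that depend only on $\epsilon$. The last algorithm is randomized, and its ratio holds in expectation. All the others are deterministic.}\label{tab:results}
\begin{tabular}{llll}
\toprule
Problem & Update time & Type & Reference\\
\midrule
Vertex cover & $O(\epsilon^{-2})$ & amortized & \cite{BK19}\\
 & $O_\epsilon(\log^3 n)$ & worst-case & \cite{BHN17}\\
 & $O_\epsilon(\log^2 n)$ & worst-case & \cite{BHNW21}\\
 & $O_\epsilon(\log n)$ & worst-case & \cite{SUZ24}\\
 & $O(\epsilon^{-3})$ & worst-case & Sec.~\ref{sec:worst}\\
\midrule
Matching size & $O(\epsilon^{-7})$ & worst-case & Sec.~\ref{subsec:size}\\
Matching & $O(\epsilon^{-8})$ & worst-case & Sec.~\ref{subsec:rounding}\\
\bottomrule
\end{tabular}
\end{table}

Table~\ref{tab:results} lists our bounds together with earlier ones.

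Our main result is a deterministic algorithm with worst-case update time $O(\epsilon^{-3})$ that maintains a vertex cover and a fractional matching whose sizes are within a factor $2+\epsilon$ of each other. Both are therefore $(2+\epsilon)$-approximate, and each update changes only $O(\epsilon^{-3})$ vertices of the cover. Under the unique games conjecture, no constant ratio below $2$ is possible even with polynomial update time~\cite{KR08}.

Next, we consider matchings in general graphs. We deterministically maintain a $(2+\epsilon)$-approximation of $\mu(G)$ with worst-case update time $O(\epsilon^{-7})$. Against an oblivious adversary, we maintain a matching of expected size at least $\mu(G)/(2+\epsilon)$ with worst-case update time $O(\epsilon^{-8})$. The earlier worst-case bounds for this ratio are polylogarithmic~\cite{ACCSW18,BFH19,CS18,Kiss22}, although they come with high-probability or deterministic guarantees.

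Finally, we consider the recursive procedure that decides whether a vertex is matched by the greedy algorithm under a random edge order. This procedure underlies many sublinear-time algorithms for vertex cover and matching. Behnezhad~\cite{Beh21} proved that it makes $O(\bar d\log n)$ recursive calls in expectation from a random vertex, where $\bar d$ is the average degree. We prove that the expectation is exactly $\bar d$ in every graph.

Our dynamic results do not extend as they stand to arbitrary vertex weights or to set cover with frequency above two. We also do not know how to maintain the integral matching deterministically in constant time.

\subsection{Proof Overview}

The primal-dual algorithm analyzed in~\cite{KY} raises all edge values at unit speed and freezes the edges at a vertex once its residual capacity is zero. To compare two executions, Kumabe and Yoshida consider the $\ell_1$ distance between their vectors of residual capacities, called the \emph{residual distance}, and show that it never increases~\cite[Lemma~2.3]{KY}. The reason is that an edge has only two endpoints, and an edge that moves in just one execution reduces the discrepancy at one of them. Thus a discrepancy can be handed to a neighbor, but it cannot be duplicated. This principle is the starting point of our proofs.

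\paragraph{Amortized Algorithm for Vertex Cover}
Each vertex $v$ has a level $\ell(v)$, which encodes a rounded freezing time $x_{\ell(v)}$. We try to keep its residual capacity $r_v$ close to $4x_{\ell(v)}$. Our potential is essentially
\[
\sum_{v\in V}\frac{|r_v-4x_{\ell(v)}|}{x_{\ell(v)}},
\]
that is, the residual distance between the current state and the desired one, with each term divided by the freezing time. An unbalanced vertex changes one incident edge at a time, which hands part of its discrepancy to a neighbor. If the neighbor freezes later, the discrepancy counts for less there. To make progress also between vertices of the same level, we charge an edge slightly differently to its two endpoints. Every repair step then decreases the potential by $\Omega(\epsilon^2)$.

The important feature is that a balanced vertex holds only $O(1)$ potential, regardless of its degree, and a vertex far from tight holds none. Hence the potential is $O(\tau(G))$ between updates, and \emph{any} $k$ consecutive updates cost $O_\epsilon(k+\tau(G))$. In contrast, the amortized analyses in~\cite{BCH17,BHI15,BK19} allow credit proportional to the number of edges to accumulate.

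\paragraph{Worst-Case Algorithm for Vertex Cover}
We put the updates in a queue and run the amortized algorithm in the background at a constant speed. By the bound above, it never falls more than $O(\epsilon\tau(G))$ updates behind. We can afford to add the endpoints of all these updates to the cover.

\paragraph{Matching}
Edges with small values almost satisfy the odd-set constraints of the matching polytope, and they can be rounded by independent sampling. Edges with large values form a graph of bounded degree, where maximal matchings are easy to maintain.

\paragraph{Randomized Greedy Matching}
We consider paths that would be recursion stacks except for a defect at their last vertex. Exchanging two ranks hands the defect to exactly one neighbor. This operation is a bijection, so the number of recursion stacks is given by a telescoping sum.

\subsection{Related Work}

Onak and Rubinfeld~\cite{OR10} gave a constant-factor approximation for dynamic vertex cover and matching with polylogarithmic amortized update time. Against an oblivious adversary, a maximal matching can be maintained in logarithmic~\cite{BGS11} and even constant~\cite{Sol16} amortized time. Deterministic constant amortized time for vertex cover was first achieved with a large constant ratio~\cite{BCH17,GKKP17}.

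Several of our ingredients come from this line of work. Deriving edge values from geometric vertex levels is due to Bhattacharya, Henzinger, and Italiano~\cite{BHI15}. Potentials that scale the slack of a vertex according to its level appear in~\cite{BCH17,BK19}. Bhattacharya, Henzinger, and Nanongkai~\cite{BHN17} move a vertex between levels one edge at a time. Gupta and Peng~\cite{GP13} exploit the fact that a solution stays approximately optimal for a number of updates proportional to its size. Our contribution is a repair rule whose potential is bounded by the optimal value. Our rounding step follows Arar et al.~\cite{ACCSW18}.

The recursive simulation of greedy algorithms was introduced by Nguyen and Onak~\cite{NO08}. Yoshida, Yamamoto, and Ito~\cite{YYI09} bounded its average cost for independent sets by permuting ranks along recursion paths, and Dalirrooyfard, Makarychev, and Mitrovi\'c~\cite{DMM26} recently gave a simpler analysis. Behnezhad~\cite{Beh21} treated matchings by rotating ranks along such paths. Our bijection refines this approach.

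\subsection{Preliminaries}

Random variables are written in boldface. We fix $\epsilon\in(0,1]$ and let $\gamma$ be the largest power of two that is at most $\epsilon/100$. We work on a word RAM with $\Theta(\log(n/\epsilon))$-bit words and allow $O(\epsilon^{-1}n\log n)$ time to initialize the data structure for the empty graph. A deletion is specified by a pointer to the record created when the edge was inserted. If only the endpoints are given, a lazily initialized $n\times n$ table supplies this pointer in constant time.

\subsection{Organization}

Section~\ref{sec:amortized} presents the amortized algorithm, and Section~\ref{sec:worst} converts it into a worst-case algorithm. Section~\ref{sec:matching} treats matchings. Section~\ref{sec:greedy}, which can be read on its own, analyzes randomized greedy matching.

\section{Amortized Algorithm for Vertex Cover}\label{sec:amortized}

In this section, we design an algorithm whose cost is small on every interval of the update sequence. It processes each update by a sequence of constant-time \emph{operations}. During this sequence, we call the edge being inserted or deleted \emph{active}.

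\begin{theorem}\label{thm:amortized}
Let $A:=10\gamma^{-3}$. There is a deterministic algorithm that keeps a set $C\subseteq V$ and a vector $y$, changes $O(1)$ entries of them per operation, and has the following properties.
\begin{itemize}
\item[(a)] After every operation, $y$ is a fractional matching supported on the edges of the graph and the active edge, and $y(v)\geq 1-8\gamma$ for all $v\in C$.
\item[(b)] After every operation, each non-active edge $e$ has an endpoint $v\in C$ such that $(1-2\gamma)y_{e'}\leq y_e$ for all $e'\ni v$.
\item[(c)] Any $k$ consecutive updates take at most $A(k+\gamma\tau(G))$ operations, where $G$ is the graph just before the first of them.
\end{itemize}
\end{theorem}

We describe the algorithm in Section~\ref{subsec:description} and study its potential in Section~\ref{subsec:rd}. Properties (a) and (b) are proved in Section~\ref{subsec:ratio}, and (c) in Section~\ref{subsec:time}.

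\subsection{Algorithm Description}\label{subsec:description}

We use the parameters
\[
\lambda:=1+\gamma,\qquad K:=2/\gamma,\qquad x_i:=\gamma\lambda^{-2i}\quad(i=0,1,2,\dots),\qquad a:=1-\lambda^{-2}.
\]
Since $a=\gamma(2+\gamma)/\lambda^2$, we have $\gamma\leq a\leq 2\gamma$.

Each edge is represented by $K$ parallel copies, called \emph{strands}. Every vertex $v$ has a level $\ell(v)\in\mathbb{Z}_{\geq 0}$, initially zero. Every strand $s$ has a level $\ell(s)$, and one or both of its endpoints are its \emph{owners}. For each endpoint $v$ of each strand $s$, we keep the invariant
\begin{align}\label{eq:invariant}
\ell(s)\in\{\ell(v),\ell(v)+1\}\ \text{ if $v$ owns $s$},\qquad
\ell(s)\geq\ell(v)+1\ \text{ otherwise}.
\end{align}
The \emph{charge} of $s$ at $v$ is $x_{\ell(s)}$ if $v$ owns $s$, and $\lambda x_{\ell(s)}$ otherwise. By~\eqref{eq:invariant}, every charge at $v$ is at most $x_{\ell(v)}$.

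The \emph{residual} $r_v$ is one minus the sum of the charges at $v$. We define the normalized residual $\rho_v$ and the \emph{deviation} $D_v$ by
\[
\rho_v:=\frac{r_v}{x_{\ell(v)}},\qquad
D_v:=\begin{cases}|\rho_v-4| & (\ell(v)>0),\\ \max\{4-\rho_v,0\} & (\ell(v)=0).\end{cases}
\]
Initially all deviations are zero. As long as $\ell(v)$ is fixed, $D_v$ is a $1$-Lipschitz function of $\rho_v$.

We now define a \emph{step} at a vertex $v$ with $D_v>0$. Let $i=\ell(v)$. A strand at $v$ is \emph{high} if $v$ owns it and its level is $i$, \emph{middle} if $v$ does not own it and its level is $i+1$, and \emph{low} if $v$ owns it and its level is $i+1$. Their charges at $v$ are $x_i$, $x_i/\lambda$, and $x_i/\lambda^2$, respectively.

If $\rho_v<4$, then $v$ is overloaded, and we use the first applicable rule below.
\begin{itemize}
\item[(O1)] If $v$ has a high strand $s=uv$, set $\ell(s)\gets i+1$ and make $v$ its only owner.
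\item[(O2)] If $v$ has a middle strand, add $v$ to the owners of one such strand.
\item[(O3)] Otherwise, set $\ell(v)\gets i+1$.
\end{itemize}
If $\rho_v>4$, then $v$ is underloaded, and $i>0$ because $D_v>0$. We pick an arbitrary low strand $s=uv$, if there is one, and proceed as follows.
\begin{itemize}
\item[(U1)] If $u$ does not own $s$, set $\ell(s)\gets i$, and add $u$ to the owners of $s$ if $\ell(u)=i$.
\item[(U2)] If $u$ owns $s$, remove $v$ from the owners of $s$.
\item[(U3)] If $v$ has no low strand, set $\ell(v)\gets i-1$.
\end{itemize}
We call (O1) and (U1) \emph{transfers to $u$}. The other four steps are \emph{local}.

\begin{algorithm}[t!]
\caption{Amortized algorithm for dynamic vertex cover}\label{alg:update}
\Procedure{\textnormal{\textsc{Update}$(e)$}}{
\For{$K$ times}{
\eIf{$e$ is being inserted}{
Add a strand of $e$ whose level is the maximum level of an endpoint of $e$, and whose owners are the endpoints attaining this maximum\;
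}{
Remove a strand of $e$\;
}
Push both endpoints of $e$ onto the stack\;
\While{the stack is nonempty}{
Let $v$ be the top vertex, and compute $\widetilde D_v$ with $|\widetilde D_v-D_v|\leq 1/4$\;
\eIf{$\widetilde D_v\leq 3/4$}{
Pop $v$\;
}{
Perform a step at $v$, and push $u$ if the step is a transfer to $u$\;
}
}
}
}
\end{algorithm}

Algorithm~\ref{alg:update} shows how an update is processed. A vertex may occur on the stack more than once. The estimate $\widetilde D_v$ is used only to avoid exact arithmetic. What matters is that a step requires $D_v>1/2$ and a pop requires $D_v\leq 1$. An \emph{operation} is the addition or removal of a strand, a step, or a pop, together with the accompanying pushes.

The output is
\[
C:=\{v\in V:\ell(v)>0\},\qquad y_e:=\sum_{s\text{ strand of }e}\widehat x_{\ell(s)},
\]
where $\widehat x_i\in[(1-\gamma^2)x_i,x_i]$ is a fixed-point approximation of $x_i$ specified in Section~\ref{subsec:time}.

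\subsection{Residual Distance}\label{subsec:rd}

We define the \emph{scaled residual distance} as $\mathrm{RD}:=\sum_{v\in V}D_v$. The next lemma is our counterpart of the monotonicity lemma in~\cite{KY}.

\begin{lemma}\label{lem:step}
Suppose that~\eqref{eq:invariant} holds and a step is performed at a vertex $v$ with $1/2<D_v\leq 3$. Then~\eqref{eq:invariant} still holds, and every strand still has an owner. Moreover:
\begin{itemize}
\item[(i)] A local step decreases $D_v$ by at least $a/3$ and changes no other deviation.
\item[(ii)] A transfer to $u$ decreases $D_v$ by $a$, increases $D_u$ by at most $a/\lambda$, and changes no other deviation.
\end{itemize}
In particular, $\mathrm{RD}$ decreases by at least $\gamma^2$.
\end{lemma}
\begin{proof}
Let $i=\ell(v)$. No rule removes the last owner of a strand. We will see that each step moves $\rho_v$ toward $4$ by at most $1/2$. Since $D_v>1/2$, the deviation $D_v$ then decreases by the same amount. The only exception is a step (U3) that reaches level zero, in which case $D_v$ drops to zero.

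We begin with transfers. In (O1), a high strand becomes low, and in (U1), a low strand becomes high. Hence~\eqref{eq:invariant} is preserved at $v$, and $\rho_v$ moves toward $4$ by $1-\lambda^{-2}=a$. The table lists all cases at $u$. Its second column follows from~\eqref{eq:invariant} before the step.
\[
\begin{array}{llll}
\toprule
\text{Case} & \text{Level of }u & \text{Charge at }u & \text{Afterwards}\\
\midrule
\text{(O1), $u$ owned $s$} & \ell(u)\leq i & x_i\to x_i/\lambda & \ell(s)=i+1,\ u\text{ is not an owner}\\
\text{(O1), otherwise} & \ell(u)\leq i-1 & \lambda x_i\to x_i/\lambda & \ell(s)=i+1,\ u\text{ is not an owner}\\
\text{(U1), $u$ is added} & \ell(u)=i & x_i/\lambda\to x_i & \ell(s)=i,\ u\text{ is an owner}\\
\text{(U1), otherwise} & \ell(u)\leq i-1 & x_i/\lambda\to\lambda x_i & \ell(s)=i,\ u\text{ is not an owner}\\
\bottomrule
\end{array}
\]
In every row, \eqref{eq:invariant} holds at $u$ afterwards. In the first and third rows, $x_{\ell(u)}\geq x_i$, so $\rho_u$ changes by at most
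\[
1-\lambda^{-1}=\gamma/\lambda\leq a/\lambda.
\]
In the other two rows, $x_{\ell(u)}\geq\lambda^2x_i$, so $\rho_u$ changes by at most
\[
(\lambda-\lambda^{-1})\lambda^{-2}=a/\lambda.
\]
This proves (ii).

In (O2), a middle strand becomes low, and in (U2), a low strand becomes middle. Nothing changes at the other endpoint. The invariant is preserved, and $\rho_v$ moves toward $4$ by $\lambda^{-1}-\lambda^{-2}=a/(2+\gamma)\geq a/3$.

In (O3), the strands owned by $v$ have level $i+1$, and its other strands have level at least $i+2$. Thus~\eqref{eq:invariant} holds for the new level $i+1$. No charge changes, and $\rho_v$ is multiplied by $\lambda^2$. As $1\leq\rho_v<4$, it increases by $(\lambda^2-1)\rho_v\in[a,1/2]$.

In (U3), the strands owned by $v$ have level $i$, and its other strands have level at least $i+1$. Thus~\eqref{eq:invariant} holds for the new level $i-1$. No charge changes, and $\rho_v$ is divided by $\lambda^2$. As $4<\rho_v\leq 7$, it decreases by $a\rho_v\in[a,1/2]$. This proves (i).

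The last claim follows from $a/3\geq\gamma^2$ and $a-a/\lambda=\gamma^2(2+\gamma)/\lambda^3\geq\gamma^2$.
\end{proof}

The stack prevents deviations from piling up at one vertex.

\begin{lemma}\label{lem:bounded}
After every operation, \eqref{eq:invariant} holds and $D_v\leq 3$ for all $v\in V$. Whenever the stack is empty, $D_v\leq 1$ for all $v\in V$. Adding or removing a strand increases $\mathrm{RD}$ by at most $2$.
\end{lemma}
\begin{proof}
We show by induction on the number of operations that~\eqref{eq:invariant} and the following two statements hold.
\begin{itemize}
\item Every vertex with deviation greater than $1$ is on the stack.
\item The top vertex has deviation at most $2+a$, and every other vertex has deviation at most $2$.
\end{itemize}
A strand is added or removed only when the stack is empty, so all deviations are at most $1$ beforehand. A new strand satisfies~\eqref{eq:invariant} by construction. At each endpoint $v$, the charge of the added or removed strand is at most $x_{\ell(v)}$, so $D_v$ increases by at most $1$. Both endpoints are pushed. Hence both statements hold, and $\mathrm{RD}$ increases by at most $2$.

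A pop removes a vertex of deviation at most $1$, which preserves both statements. By the induction hypothesis, Lemma~\ref{lem:step} applies to any step. A local step only decreases the deviation of the top vertex. After a transfer from $v$ to $u$, we have $D_v\leq 2$ and $D_u\leq 2+a$, and $u$ is the new top vertex.
\end{proof}

\subsection{Approximation Ratio}\label{subsec:ratio}

\begin{lemma}\label{lem:tight}
After every operation, $y$ is a fractional matching, and $y(v)\geq 1-8\gamma$ whenever $v\in C$ or $D_v>0$.
\end{lemma}
\begin{proof}
The contribution $\widehat x_{\ell(s)}$ of a strand to $y(v)$ is at most its charge at $v$, and at least $(1-\gamma^2)/\lambda=1-\gamma$ times this charge. Therefore
\[
(1-\gamma)(1-r_v)\leq y(v)\leq 1-r_v.
\]
Lemma~\ref{lem:bounded} gives $\rho_v\geq 1$, so $r_v>0$ and $y(v)<1$. If $v\in C$ or $D_v>0$, then $\rho_v\leq 7$, so $r_v\leq 7x_0=7\gamma$. In this case, $y(v)\geq(1-\gamma)(1-7\gamma)\geq 1-8\gamma$.
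\end{proof}

\begin{lemma}\label{lem:cover}
After every operation, each non-active edge $e$ has an endpoint $v\in C$ such that $(1-2\gamma)y_{e'}\leq y_e$ for all $e'\ni v$.
\end{lemma}
\begin{proof}
The edge $e$ has $K$ strands. Take one of maximum level, and let $v$ be one of its owners. By~\eqref{eq:invariant}, all strands of $e$ have level at most $\ell(v)+1$. Hence
\[
y_e\geq K(1-\gamma^2)\lambda^{-2}x_{\ell(v)}\geq(1-2\gamma)Kx_{\ell(v)}.
\]
If $\ell(v)=0$, this gives $y_e\geq 2(1-2\gamma)>1$, contradicting Lemma~\ref{lem:tight}. Thus $v\in C$. Every strand at $v$ has level at least $\ell(v)$, so $y_{e'}\leq Kx_{\ell(v)}$ for all $e'\ni v$.
\end{proof}

\subsection{Running Time}\label{subsec:time}

\begin{lemma}\label{lem:window}
Any $k$ consecutive updates take at most $A(k+\gamma\tau(G))$ operations, where $G$ is the graph just before the first of them.
\end{lemma}
\begin{proof}
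Just before the first update, the stack is empty, so all deviations are at most $1$. By Lemma~\ref{lem:tight}, each vertex with positive deviation has $y(v)\geq 2/3$. Since $y$ is then a fractional matching of $G$, we have
\[
\mathrm{RD}\leq\frac32\sum_{v\in V}y(v)=3|y|\leq 3\tau(G).
\]
The $k$ updates add or remove $Kk$ strands. Since $\mathrm{RD}\geq 0$, Lemmas~\ref{lem:step} and~\ref{lem:bounded} show that the number $S$ of steps satisfies
\[
S\leq\gamma^{-2}\bigl(3\tau(G)+2Kk\bigr).
\]
There are at most $2Kk+S$ pushes, and hence at most that many pops. The number of operations is therefore at most
\[
3Kk+2S\leq\frac{6k}{\gamma}+\frac{8k}{\gamma^3}+\frac{6\tau(G)}{\gamma^2}\leq A(k+\gamma\tau(G)).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:implementation}
Each operation can be implemented in $O(1)$ time.
\end{lemma}
\begin{proof}
Consider any state in which~\eqref{eq:invariant} holds and all deviations are at most $3$. If $\ell(v)>0$, then $r_v\leq 7x_{\ell(v)}$, and $v$ has at most $Kn$ strands. Hence
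\[
1\leq(7+Kn)x_{\ell(v)}\leq(2n+1)\lambda^{-2\ell(v)}.
\]
Thus all levels are $O(\gamma^{-1}\log n)$, and all values $x_i$ in use are $\Omega(\gamma/n)$.

For each vertex $v$ and level $i$, we keep two doubly linked lists of the level-$i$ strands at $v$: those that $v$ owns and the others. A high, middle, or low strand can then be found in constant time. Changing a strand affects $O(1)$ lists. Changing $\ell(v)$ affects no list and no charge, because the lists are indexed by the levels of the strands.

We tabulate lower approximations of $x_i$ and $\lambda x_i$ that are multiples of $2^{-B}$ and have error $O(2^{-B})$. The first of these is $\widehat x_i$. For each $v$, we keep the exact sum of the tabulated charges, which determines $r_v$ up to $O(Kn2^{-B})$. For a suitable $B=O(\log(n/\gamma))$, we have $\widehat x_i\geq(1-\gamma^2)x_i$, and we obtain $\rho_v$ up to $1/4$ in constant time. This gives $\widetilde D_v$, and it determines the sign of $\rho_v-4$ whenever $D_v>1/2$.
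\end{proof}

Lemmas~\ref{lem:tight}--\ref{lem:implementation} together establish Theorem~\ref{thm:amortized}.

\section{Worst-Case Algorithm for Vertex Cover}\label{sec:worst}

We are now ready for our main result.

\begin{theorem}\label{thm:main}
For every $\epsilon\in(0,1]$, there is a deterministic algorithm with worst-case update time $O(\epsilon^{-3})$ that maintains a vertex cover $C^+$ and a fractional matching $y^+$ satisfying
\[
|C^+|\leq(2+\epsilon)|y^+|\leq(2+\epsilon)\tau(G).
\]
\end{theorem}

\subsection{Algorithm Description}

\begin{algorithm}[t!]
\caption{Worst-case algorithm for dynamic vertex cover}\label{alg:buffered}
\Procedure{\textnormal{\textsc{BufferedUpdate}$(e)$}}{
Append the update of $e$ to the queue\;
\For{$2A$ times, or until the queue is empty}{
Execute the next operation of \textsc{Update} for the first update in the queue\;
\lIf{that update is now finished}{remove it from the queue}
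}
}
\end{algorithm}

Algorithm~\ref{alg:buffered} runs \textsc{Update} in the background. Let $P$ be the set of endpoints of the updates in the queue. Call an edge \emph{settled} if its insertion is finished and its deletion has not been requested. Here, a reinserted edge is regarded as a new edge. We output
\[
C^+:=C\cup P,\qquad y^+_e:=\begin{cases}y_e & (e\text{ is settled}),\\ 0 & (\text{otherwise}).\end{cases}
\]
With one counter per vertex and one flag per edge, both can be stored explicitly in $O(A)$ time per update.

\subsection{Queue Length}

Let $G_t$ be the graph after $t$ updates, and let $q_t$ be the length of the queue when the $t$-th call of \textsc{BufferedUpdate} returns. We set $q_0=0$.

\begin{lemma}\label{lem:queue}
For every $t$, we have $q_t\leq 2\gamma\tau(G_t)$.
\end{lemma}
\begin{proof}
Let $t_0\leq t$ be the last time with $q_{t_0}=0$, and let $k=t-t_0$. Clearly $q_t\leq k$. Each of the calls $t_0+1,\dots,t$ executes $2A$ operations, and all of them belong to the updates $t_0+1,\dots,t$. Theorem~\ref{thm:amortized}(c) gives
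\[
2Ak\leq A\bigl(k+\gamma\tau(G_{t_0})\bigr).
\]
An update changes $\tau$ by at most one, so $k\leq\gamma\tau(G_{t_0})\leq\gamma(\tau(G_t)+k)$. It follows that $k\leq 2\gamma\tau(G_t)$.
\end{proof}

\subsection{Putting Things Together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The update time is $O(A)=O(\epsilon^{-3})$. Fix a time $t$, and write $q=q_t$.

A settled edge is covered by $C$, by Theorem~\ref{thm:amortized}(b). Any other edge of $G_t$ has its insertion in the queue and is covered by $P$. Hence $C^+$ is a vertex cover of $G_t$. Settled edges belong to $G_t$, so $y^+$ is a fractional matching of $G_t$.

Every unsettled edge with $y_e>0$ has an update in the queue, so $|y|\leq|y^+|+q$. By Theorem~\ref{thm:amortized}(a), we have
\[
|C^+|\leq\frac{2|y|}{1-8\gamma}+2q\leq\frac{2|y^+|}{1-8\gamma}+5q\leq\frac{2|y^+|}{1-8\gamma}+10\gamma|C^+|,
\]
where the last inequality uses Lemma~\ref{lem:queue} and $\tau(G_t)\leq|C^+|$. Therefore $|C^+|\leq 2|y^+|/(1-18\gamma)\leq(2+\epsilon)|y^+|$.
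\end{proof}

\section{Matching}\label{sec:matching}

In a non-bipartite graph, a fractional matching can be larger than $\mu(G)$ by a factor of $3/2$. In this section, we use Theorem~\ref{thm:amortized}(b) to avoid this loss.

\begin{theorem}\label{thm:matching}
For every $\epsilon\in(0,1]$, the following algorithms exist.
\begin{itemize}
\item A deterministic algorithm with worst-case update time $O(\epsilon^{-7})$ that maintains a number in $[\mu(G)/(2+\epsilon),\mu(G)]$.
\item A randomized algorithm with worst-case update time $O(\epsilon^{-8})$ that maintains a matching $\bm M$ such that, against an oblivious adversary, $\E[|\bm M|]\geq\mu(G)/(2+\epsilon)$ after each update.
\end{itemize}
\end{theorem}

We use the following standard consequence of Edmonds' description of the matching polytope. A proof is included in Appendix~\ref{apx:blossom}.

\begin{lemma}\label{lem:blossom}
Let $F$ be a simple graph, let $g$ be a convex combination of indicator vectors of matchings of $F$, and let $z\in[0,\gamma^2]^{E(F)}$. If $z+g$ is a fractional matching, then $|z+g|\leq(1+\gamma)\mu(F)$.
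\end{lemma}

\subsection{Matching Size}\label{subsec:size}

We run Algorithm~\ref{alg:buffered}. Let $d:=8\gamma^{-3}$ and $z_e:=\min\{y^+_e,1/d\}$. We call an edge \emph{heavy} if $y^+_e\geq 1/d$. Each vertex has at most $d$ heavy edges.

For $j=1,\dots,1/\gamma$, let $V_j:=\{v\in V:z(v)\leq 1-j\gamma\}$. We maintain a maximal matching $M_j$ among the heavy edges with both endpoints in $V_j$, and we define $g:=\gamma\sum_j\mathbf{1}_{M_j}$.

\begin{lemma}\label{lem:size}
After each update, $z+g$ is a fractional matching and $|z+g|\geq(1-18\gamma)\mu(G)/2$.
\end{lemma}
\begin{proof}
Write $f=z+g$. A vertex $v$ belongs to at most $(1-z(v))/\gamma$ of the sets $V_j$, so $f(v)\leq 1$.

Let $e=uv$ be an edge with no endpoint in $P$. We claim that $f(u)+f(v)\geq 1-10\gamma$. Note that $e$ is settled, and $y^+$ agrees with $y$ on all edges at $u$ and $v$.

Suppose first that $e$ is not heavy, and let $v$ be the endpoint given by Theorem~\ref{thm:amortized}(b). Every $e'\ni v$ satisfies $(1-2\gamma)y_{e'}<1/d$, and hence $z_{e'}\geq(1-2\gamma)y_{e'}$. Since $v\in C$, we get
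\[
z(v)\geq(1-2\gamma)(1-8\gamma)\geq 1-10\gamma.
\]
Suppose next that $e$ is heavy, with $z(u)\geq z(v)$. Both endpoints belong to $V_j$ for at least $(1-z(u))/\gamma-1$ indices $j$. For each of them, $M_j$ matches $u$ or $v$ by maximality. Thus $g(u)+g(v)\geq 1-z(u)-\gamma$, and the claim follows.

By Lemma~\ref{lem:queue}, we have $|P|\leq 4\gamma\tau(G)\leq 8\gamma\mu(G)$. Summing the claim over the edges of a maximum matching that avoid $P$ gives $2|f|\geq(1-10\gamma)(1-8\gamma)\mu(G)$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:matching}]
We output $|z+g|/(1+\gamma)$. By Lemmas~\ref{lem:blossom} and~\ref{lem:size}, this number is at most $\mu(G)$ and at least $(1-19\gamma)\mu(G)/2\geq\mu(G)/(2+\epsilon)$.

An update makes $O(\gamma^{-3})$ changes to $y^+$. For each $j$, one such change adds or removes at most one heavy edge and at most two vertices of $V_j$. We restore maximality of $M_j$ by scanning the heavy edges at the $O(1)$ affected vertices and their former partners, which takes $O(d)$ time. The total time is $O(\gamma^{-3}\cdot\gamma^{-1}\cdot d)=O(\epsilon^{-7})$.
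\end{proof}

\subsection{Rounding}\label{subsec:rounding}

We sample a subgraph of bounded degree and apply the following algorithm to it.

\begin{lemma}[\cite{GP13}]\label{lem:gp}
In a dynamic graph whose maximum degree never exceeds $\Delta$, a $(1+\gamma)$-approximate maximum matching can be maintained deterministically with worst-case update time $O(\Delta\gamma^{-2})$.
\end{lemma}

When an edge $e$ is inserted, we draw $\bm\theta_e$ uniformly from $[0,1)$. Let $\bm H$ consist of the current edges with $\bm\theta_e<dz_e$. Since $dz_e$ is a dyadic number with $O(\log(n/\gamma))$ bits, only that many bits of $\bm\theta_e$ are needed.

To bound the degrees, we use the marking rule of Solomon~\cite{Sol18}. Each vertex $v$ marks $\min\{2d,\deg_{\bm H}(v)\}$ of its edges in $\bm H$, and $\bm H'$ consists of the edges marked by both endpoints. A change to $\bm H$ requires $O(1)$ changes to the marks and to $\bm H'$. We obtain $\bm M$ by applying Lemma~\ref{lem:gp} to $\bm H'$.

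\begin{proof}[Proof of the second part of Theorem~\ref{thm:matching}]
An update causes $O(\gamma^{-3})$ changes to $\bm H'$, each of which costs $O(d\gamma^{-2})$. The update time is therefore $O(\epsilon^{-8})$.

Fix a time. The vectors $z$ and $g$ depend only on the update sequence, so each edge $e$ belongs to $\bm H$ independently with probability $dz_e$. Call $v$ \emph{crowded} if $\deg_{\bm H}(v)>dz(v)+\gamma d$. Let $\bm F$ consist of the edges of $\bm H$ with no crowded endpoint. A vertex that is not crowded marks all its edges, so $\bm F\subseteq\bm H'$.

Condition on $e\in\bm H$. At an endpoint $v$ of $e$, the number of other edges of $\bm H$ has mean at most $dz(v)$ and variance at most $d$. By Chebyshev's inequality, $v$ is crowded with probability at most
\[
\frac{d}{(\gamma d-1)^2}\leq\frac{4}{\gamma^2d}=\frac{\gamma}{2}.
\]
It follows that $\Pr[e\in\bm F]\geq(1-\gamma)dz_e$.

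Define $\bm f_e:=(1/d+g_e)/(1+\gamma)$ for $e\in\bm F$. For every $v$, we have
\[
\bm f(v)\leq\frac{z(v)+\gamma+g(v)}{1+\gamma}\leq 1.
\]
The restriction of $g/(1+\gamma)$ to $\bm F$ is a convex combination of matchings of $\bm F$. Lemma~\ref{lem:blossom} therefore gives $\mu(\bm F)\geq|\bm f|/(1+\gamma)$. Moreover, $g$ is supported on heavy edges, for which $dz_e=1$. Hence
\[
\E[|\bm f|]\geq\frac{1-\gamma}{1+\gamma}\sum_e dz_e\left(\frac1d+g_e\right)=\frac{1-\gamma}{1+\gamma}\,|z+g|.
\]
By Lemmas~\ref{lem:size} and~\ref{lem:gp}, we conclude that
\[
\E[|\bm M|]\geq\frac{(1-\gamma)(1-18\gamma)}{(1+\gamma)^3}\cdot\frac{\mu(G)}{2}\geq(1-22\gamma)\frac{\mu(G)}{2}\geq\frac{\mu(G)}{2+\epsilon}.\qedhere
\]
\end{proof}

\section{Randomized Greedy Matching}\label{sec:greedy}

In this section, $G=(V,E)$ is a fixed simple graph with $m$ edges. Given a bijection $\pi\colon E\to\{1,\dots,m\}$, the greedy algorithm scans the edges in increasing order of the \emph{rank} $\pi(e)$ and takes each edge whose endpoints are both unmatched. A vertex is \emph{free at $r$} if it is not matched by an edge of rank less than $r$. This property depends only on which edges have ranks $1,\dots,r-1$, in order.

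\begin{algorithm}[t!]
\caption{Recursive oracle for the greedy matching~\cite{Beh21,NO08}}\label{alg:free}
\Procedure{\textnormal{\textsc{Free}$(v,r)$}}{
\For{each edge $e=uv$ with $\pi(e)<r$, in increasing order of $\pi(e)$}{
\lIf{\textnormal{\textsc{Free}$(u,\pi(e))$}}{\Return false}
}
\Return true\;
}
\end{algorithm}

By induction on $r$, the call \textsc{Free}$(v,r)$ in Algorithm~\ref{alg:free} returns true exactly when $v$ is free at $r$. Its loop reaches an edge $e\ni v$ exactly when $\pi(e)<r$ and $v$ is free at $\pi(e)$. Let $T(v,\pi)$ be the number of recursive calls generated by \textsc{Free}$(v,m+1)$, not counting this initial call. The oracle in~\cite{Beh21} also caches its answers, which can only reduce the number of calls.

\begin{theorem}\label{thm:greedy}
For a uniformly random bijection $\bm\pi$, we have $\sum_{v\in V}\E[T(v,\bm\pi)]=2m$.
\end{theorem}

Fix an ordered pair $(u_0,u_1)$ of adjacent vertices. A \emph{chain of length $k\geq 1$} consists of a bijection $\pi$ and a walk $u_0,u_1,\dots,u_k$, with edges $e_i=u_{i-1}u_i$, such that
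\begin{itemize}
\item $\pi(e_1)<\dots<\pi(e_k)$,
\item $u_i$ is free at $\pi(e_i)$ for $1\leq i<k$, and
\item $u_k$ is free at $\pi(e_{k-1})$ if $k\geq 2$.
\end{itemize}
The chain is \emph{complete} if $u_k$ is also free at $\pi(e_k)$. For a fixed $\pi$, complete chains correspond exactly to recursion stacks that start with an initial call \textsc{Free}$(u_k,m+1)$ and end with a call from $u_1$ to $u_0$.

\begin{lemma}\label{lem:bijection}
The incomplete chains of length $k$ are in bijection with the chains of length $k+1$.
\end{lemma}
\begin{proof}
In an incomplete chain of length $k$, the vertex $u_k$ is matched by a unique edge $e_{k+1}=u_ku_{k+1}$, whose rank $r$ is less than $\pi(e_k)$. If $k\geq 2$, then $r\geq\pi(e_{k-1})$ by the third condition. This inequality is strict, because $G$ is simple and so $u_k$ is not an endpoint of $e_{k-1}$. Both $u_k$ and $u_{k+1}$ are free at $r$. Now exchange the ranks of $e_k$ and $e_{k+1}$, and append $u_{k+1}$ to the walk. Freeness at ranks up to $r$ is unaffected, and $e_k$ now has rank $r$. Hence we obtain a chain of length $k+1$.

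Conversely, take a chain of length $k+1$, and let $r$ be the rank of $e_k$. Both $u_k$ and $u_{k+1}$ are free at $r$. Exchange the ranks of $e_k$ and $e_{k+1}$, and remove $u_{k+1}$ from the end of the walk. Freeness at ranks up to $r$ is again unaffected, so we obtain a chain of length $k$. The greedy algorithm now takes $e_{k+1}$ at rank $r$, so this chain is incomplete, and $e_{k+1}$ is the edge that matches $u_k$. The two maps are therefore inverse to each other.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:greedy}]
Let $N_k$ be the number of chains of length $k$. We have $N_1=m!$ and $N_{m+1}=0$. By Lemma~\ref{lem:bijection}, the number of complete chains is
\[
\sum_{k=1}^m(N_k-N_{k+1})=m!.
\]
Thus the expected number of calls from $u_1$ to $u_0$, summed over all initial vertices, is exactly one. Summing over the $2m$ ordered pairs $(u_0,u_1)$ completes the proof.
\end{proof}

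\appendix

\section{Proof of Lemma~\ref{lem:blossom}}\label{apx:blossom}

Edmonds' theorem~\cite{Edm65} states that a fractional matching is a convex combination of matchings if and only if, for every vertex set of odd size $s\geq 3$, the edges inside the set have total value at most $(s-1)/2$.

Fix such a set, and let $w$ be the total value of $z+g$ inside it. Recall that $1/\gamma$ is an integer. If $s\geq 1/\gamma+1$, then the degree constraints give
\[
w\leq\frac s2\leq(1+\gamma)\frac{s-1}{2}.
\]
Otherwise $s\leq 1/\gamma$. Since $F$ is simple and $g$ satisfies the odd-set constraint, we have
\[
w\leq\frac{s-1}{2}+\gamma^2\binom s2\leq(1+\gamma)\frac{s-1}{2}.
\]
Hence $(z+g)/(1+\gamma)$ is a convex combination of matchings of $F$, and its size is at most $\mu(F)$. \qed

\end{document}
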